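\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K(n)}
\newcommand{\E}{\mathcal E}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Mx}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\HSC}{HSC}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Gram}{Gram}

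\title[Limit spaces and holomorphic sectional curvature]{Cheeger--Colding convergence theorems for holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M_i,\omega_i)$ be compact K\"ahler manifolds of complex dimension $n$ with holomorphic sectional curvature $\HSC\geq-1$. No bound on the Ricci curvature or the volume is assumed. We prove that a subsequence converges in the pointed measured Gromov--Hausdorff sense, that the limit is rectifiable with Euclidean tangent cones almost everywhere, and that the volume measures converge to the $2n$-dimensional Hausdorff measure. If the limit is compact, then every eigenvalue of the Laplacian converges. The main tool is a Lipschitz approximation theorem derived from Bochner--Kodaira type identities.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound for the Ricci curvature gives estimates for the diameter, the volume and the first eigenvalue of a Riemannian manifold. It also has a much stronger consequence: the volume and the whole spectrum vary continuously with the underlying metric measure space. The statement about the spectrum was conjectured by Fukaya (\cite{Fuk87}), and the following results were obtained in \cite{Col97}, \cite{CC97} and \cite{CC00}.

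\begin{thm}[Colding, Cheeger--Colding]\label{CC}
Let $(X,d,\mu)$ be a pointed measured Gromov--Hausdorff limit of complete Riemannian $m$-manifolds with $\mathrm{Ric}\geq-(m-1)$. Then $X$ is rectifiable, its tangent cones are Euclidean almost everywhere, and the volume measures converge to $\Hm^m$. If $X$ is compact, the eigenvalues of the Laplacians converge to those of $X$.
\end{thm}

\noindent This theory underlies the study of degenerating K\"ahler metrics, see \cite{DS14}, \cite{LS22}, \cite{Lot21} and \cite{DL26}. In each of these works the Ricci curvature is bounded from below.

A lower bound for the holomorphic sectional curvature does not give one for the Ricci curvature. Nevertheless, the two conditions have similar consequences. Complete K\"ahler manifolds with $\HSC\geq2$ are compact and simply connected (\cite{Tsu57}), and they are projective and rationally connected (\cite{Yan18}). Liu (\cite{Liu16}) proved a three circle theorem under $\HSC\geq0$. Comparison theorems for the Laplacian of the distance function use an additional bound, for instance on the orthogonal Ricci curvature (\cite{NZ18}). Wang and Yang (\cite{WY25}) found a Bochner--Kodaira identity which bounds the first eigenvalue with no such addition, and the optimal constant was obtained in \cite{FWY26}.

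\begin{thm}[Fan--Wang--Yang]
A compact K\"ahler manifold with $\HSC\geq2$ has $\lambda_1\geq4$, with equality only for $(\C\mathbb P^1,\omega_{\mathrm{FS}})$.
\end{thm}

\noindent The sharp bound for the total volume appears in \cite{DS26}, and the sharp bound for balls in \cite{GZ26}. We write $\K$ for the class of compact connected K\"ahler manifolds of complex dimension $n$ with $\HSC\geq-1$, and we use the following case of \cite[Theorem~1.1]{GZ26}.

\begin{thm}[Ge--Zhang]\label{GZ}
If $M\in\K$, then $\vol B(x,r)\leq\frac{\pi^n}{n!}\big(2\sinh\frac r2\big)^{2n}$ for all $x\in M$ and $r>0$.
\end{thm}

These are the analogues of the theorems of Myers, Lichnerowicz and Bishop. Our main result is that all the conclusions of Theorem \ref{CC} hold for holomorphic sectional curvature as well.

\begin{thm}\label{main}
Let $M_i\in\K$, $p_i\in M_i$ and $\mu_i=\vol/\vol B(p_i,1)$. A subsequence of $(M_i,\mu_i,p_i)$ converges in the pointed measured Gromov--Hausdorff sense. Along any such subsequence, with limit $(X,d,\mu,p)$, the following hold.
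\begin{enumerate}
\item The Cheeger energy of $X$ is a quadratic form, and it is the $\Gamma$-limit of the Dirichlet energies of $M_i$. If $X$ is compact, then
\[ \lim_{i\to\infty}\lambda_k(M_i)=\lambda_k(X)\qquad\text{for every }k. \]
\item For $\mu$-almost every $x$ there is an integer $k(x)\leq2n$ such that every tangent cone at $x$ is the Euclidean space $\R^{k(x)}$ with a multiple of Lebesgue measure. For each $\eps>0$, almost all of $X$ is covered by countably many Borel sets $U$, each $(1+\eps)$-bi-Lipschitz to a subset of some $\R^k$ and satisfying $\mu|_U\ll\Hm^k$.
\item If $x_i\to x$ and $r>0$, then
\[ \lim_{i\to\infty}\vol B(x_i,r)=\Hm^{2n}(B(x,r)). \]
\end{enumerate}
\end{thm}

\noindent Here $\lambda_k(X)$ is the $k$-th min-max value of the Cheeger energy, which is $+\infty$ for $k\geq1$ if $X$ is a point. The sequence is allowed to collapse. For a smooth limit, (1) and (3) give:

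\begin{cor}
If $M_i\in\K$ converge in the Gromov--Hausdorff sense to a closed Riemannian manifold $N$ of real dimension $2n$, then $\vol(M_i)\to\vol(N)$ and $\lambda_k(M_i)\to\lambda_k(N)$ for every $k$.
\end{cor}

The proof of Theorem \ref{CC} rests on Laplacian comparison, the Cheng--Yau gradient estimate and the almost splitting theorem. We have none of these. We do prove volume doubling and a Poincar\'e inequality, but these do not imply spectral convergence, as homogenization shows (see the discussion in \cite{NRV25}). One must exclude oscillations of the metric, and also thin shortcuts which change distances but carry no volume. Shortcuts are excluded by the following result.

\begin{thm}\label{approx}
There are continuous nondecreasing functions $\Phi_k:[0,\infty)\to[0,\infty)$, depending only on $k\geq0$ and $n$, such that
\[ \Phi_0(t)=t^2/2,\qquad \sup_k\Phi_k(\theta)<\infty\quad\text{for every }\theta<1, \]
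and the following holds. Let $M\in\K$ and $dm=w\,d\vol$, where $\log w$ is $\beta$-Lipschitz. Let $f$ be Lipschitz with $|f|\leq L$, and let $\Lambda\geq1$. Then there is a $1$-Lipschitz function $h$ with $|h|\leq L$ such that, for all $k\geq0$,
\begin{equation}\label{approxineq}
\frac\Lambda2\int_M(f-h)^2\,dm\leq\exp\Big(\frac{C(n,\beta,L,\Lambda)}{\sqrt{k+1}}\Big)\int_M\Phi_k(|\nabla f|)\,dm .
\end{equation}
\end{thm}

\noindent Oscillations are excluded by a polarized version of the Bochner--Kodaira formula of \cite{WY25}. It bounds the Hessian of a function along the gradient of any other function, although it gives no bound for the full Hessian.

\begin{thm}\label{hess}
Let $M\in\K$, let $f,h\in C^2(M,\R)$ and let $\chi$ be Lipschitz. Then
\begin{multline*}
\int_M\chi^2\big(|\nabla_{\nabla h}\nabla f|^2+|\nabla_{J\nabla h}\nabla f|^2\big)\\
\leq C(n)\int_M\Big(\chi^2\big(|\Delta f|^4+|\Delta h|^4\big)+\big(\chi^2+|\nabla\chi|^2\big)\big(|\nabla f|^4+|\nabla h|^4\big)\Big).
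\end{multline*}
\end{thm}

\noindent Theorem \ref{main} cannot be reduced to a synthetic Ricci curvature bound on the limit.

\begin{example}
For $\eps\geq0$ let
\[ M_\eps=\big\{(x,y,z)\in\C^2\times\C^4\times\C:\ |x|^2-|y|^2=\eps,\ |y|^2+|z|^2=1\big\}\big/T^2, \]
where $(s,t)\cdot(x,y,z)=(sx,s^{-1}ty,tz)$. For $\eps>0$ this is a smooth K\"ahler quotient of flat space, of dimension $n=5$, so $\HSC\geq0$ by \cite{Kob87}. The limit $M_0$ is smooth except at one point, where it is asymptotic to the K\"ahler cone $\{|x|=|y|\}/S^1$. The base of this cone is $\C\mathbb P^1\times\C\mathbb P^3$, each factor having holomorphic sectional curvature $8$. In the directions of $\C\mathbb P^1$ the cone has Ricci curvature $(8-2n)/r^2=-2/r^2$. Hence $(M_0,\Hm^{10})$ satisfies $\mathrm{CD}(K,\infty)$ for no $K\in\R$.
\end{example}

\noindent Our argument identifies the tangent cones at almost every point without a splitting theorem. The splitting theorem for these limits is not proved here.

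\begin{conjecture}
If $\HSC(M_i)\geq-\eps_i$ with $\eps_i\to0$ and the limit $X$ contains a line, then $X$ is isometric to a product $\R\times X'$.
\end{conjecture}

\section{Proof of the main theorem}

In this section we deduce Theorem \ref{main} from Theorems \ref{approx} and \ref{hess}, which are proved independently in Section \ref{bochner}. We write $\Delta=\Div\nabla$, and $\HSC(v)$ is the sectional curvature of the plane spanned by $v$ and $Jv$. The operator $d^c$ is normalized by
\[ dd^cf(v,Jv)=\nabla^2f(v,v)+\nabla^2f(Jv,Jv). \]
Put $V(x,r)=\vol B(x,r)$. The class $\K$ is preserved when the metric is multiplied by a constant greater than $1$.

\subsection{Doubling and the Poincar\'e inequality}
We begin with two lemmas. The first follows \cite{GZ26} in combining the radial comparison of \cite{Liu16} with the Monge--Amp\`ere operator. A Chern--Levine--Nirenberg estimate turns this into a relative bound.

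\begin{lemma}\label{doubling}
If $M\in\K$ and $0<r\leq R\leq1$, then $V(x,R)\leq C(n)(R/r)^{2n}V(x,r)$.
\end{lemma}

\begin{proof}
It suffices to prove this with $V(x,3r)$ on the right when $3r\leq R$. Define $q$ on $(0,R]$ by
\[ q(R)=0,\qquad q'(t)=\frac{2(\cosh R-\cosh t)}{\sinh t},\qquad\text{so that}\quad q''+q'\coth t=-2 . \]
Let $\rho=d(x,\cdot)$. Let $\psi=q(\max\{\rho,r\})$ on $B(x,R)$ and $\psi=0$ elsewhere, and let $\phi$ be the largest $\omega$-plurisubharmonic function below $\psi$. Then $q(r)\leq\phi\leq\psi$, and the measure $\omega_\phi^n=(\omega+dd^c\phi)^n$ is carried by $\{\phi=\psi\}$. For this and the other facts from pluripotential theory used here, see \cite{GuZ17}.

Suppose that $\phi(y)=\psi(y)$ with $r<\rho(y)<R$. Let $\gamma$ be a minimal geodesic from $x$ to $y$, and put $\rho_\eps=\eps+d(\gamma(\eps),\cdot)$ and $v=\nabla\rho_\eps(y)$. The function $q(\rho_\eps)$ is smooth near $y$ and touches $\phi$ from above there, so $\omega+dd^cq(\rho_\eps)\geq0$ at $y$. The index form of $\sinh(t-\eps)J\gamma'(t)$ gives $\nabla^2\rho_\eps(Jv,Jv)\leq\coth(\rho(y)-\eps)$. Hence $dd^cq(\rho_\eps)(v,Jv)<-1$ for small $\eps$, a contradiction. By the comparison principle,
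\begin{equation}\label{mass}
n!\,V(x,R)\leq\int_{\{\phi<0\}}\omega^n\leq\int_{\{\phi<0\}}\omega_\phi^n\leq\int_{B(x,2r)}\omega_\phi^n .
\end{equation}

On $\overline B(x,3r)$ the function $u=\phi-q(r)$ satisfies $0\leq u<D:=CR^2$. To bound the last integral in \eqref{mass} we may assume that $\phi$ is smooth, by decreasing approximation. Let $T=\omega_\phi^j\wedge\omega^{n-1-j}$, and let $\chi$ be Lipschitz and supported in $B(x,3r)$. Integrating by parts in $\int\chi^2u\,\omega_\phi\wedge T\geq0$ and using $d\chi\wedge d^c\chi\leq|\nabla\chi|^2\omega$, we get
\[ \int\chi^2\,du\wedge d^cu\wedge T\leq\int\big(2D\chi^2+4D^2|\nabla\chi|^2\big)\,\omega\wedge T . \]
A second integration by parts then gives
\[ \int\chi^2\,\omega_\phi\wedge T\leq\int\big(3\chi^2+5D|\nabla\chi|^2\big)\,\omega\wedge T . \]
We use this $n$ times, with nested cutoffs between $B(x,2r)$ and $B(x,3r)$. The right side of \eqref{mass} is then at most $C(R/r)^{2n}V(x,3r)$.
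\end{proof}

By the usual covering argument, $V(x,R)\leq e^{CR}V(x,1)$ for $R\geq1$, and balls of radius at most $R$ have doubling constant $C(n,R)$. Gromov's theorem gives the compactness assertion of Theorem \ref{main}.

Let $\Mx_s$ be the centered maximal operator over radii at most $s$, and let $\Mx=\Mx_\infty$.

\begin{lemma}\label{pointwise}
There are $r_0,N,C>0$, depending only on $n$, such that if $M\in\K$, $f\in C^1(M)$ and $d=d(x,y)\leq r_0$, then
\[ |f(x)-f(y)|\leq Cd\,\big(\Mx_{Nd}|\nabla f|^2(x)+\Mx_{Nd}|\nabla f|^2(y)\big)^{1/2}. \]
\end{lemma}

\begin{proof}
We first prove this for Lipschitz $f$, with $\Mx$ in place of $\Mx_{Nd}$. Let $B=B(x,1)$, let $B'\subset B$ be a ball of radius $1/2$, and let $m_B,m_{B'}$ be medians of $f$ on these balls. Put $w=e^{-\beta d(x,\cdot)}$ with $\beta=\beta(n)$ so large that
\[ \int_M|\nabla f|^2w\leq C\vol(B)\,\Mx|\nabla f|^2(x). \]
Suppose that $\Mx|\nabla f|^2(x)\leq\delta$. Let $\tilde f$ be $f-m_B$ truncated at $\pm4$, and apply Theorem \ref{approx} to $\tilde f$ with $k=0$ and $\Lambda=2$. We get a $1$-Lipschitz function $h$ with $|\tilde f-h|\leq1/2$ on $B\setminus S$, where $\vol(S)\leq C\delta\vol(B)$. If $\delta=\delta(n)$ is small, then $\vol(S)<\vol(B')/2$.

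Each of the sets $\{\tilde f\geq0\}$ and $\{\tilde f\leq0\}$ meets $B\setminus S$, so $|h|\leq5/2$ on $B$. Thus $|f-m_B|\leq3$ on $B\setminus S$, and $|m_{B'}-m_B|\leq3$. By homogeneity and scaling,
\[ |m_{B'}-m_B|\leq Cr\big(\Mx|\nabla f|^2(x)\big)^{1/2} \]
whenever $B=B(x,r)$, $r\leq1$, and $B'\subset B$ has radius $r/2$. Sum this over dyadic balls centered at $x$ and at $y$, and use $B(y,d)\subset B(x,2d)$. For $d\leq1/2$ we obtain
\begin{equation}\label{unrestricted}
|f(x)-f(y)|\leq C_1d\,\big(\Mx|\nabla f|^2(x)+\Mx|\nabla f|^2(y)\big)^{1/2}.
\end{equation}

We localize by a standard device from analysis on metric spaces (compare \cite{Kei03}). Let $0\leq\chi\leq1$ be continuous, equal to $1$ on $B(x,4C_1d)$ and supported in $B(x,5C_1d)$. Take $\lambda>0$ with $\lambda^2>\Mx(\chi^2|\nabla f|^2)(x)+\Mx(\chi^2|\nabla f|^2)(y)$, and set
\[ v(z)=\inf_\gamma\int_\gamma(\chi|\nabla f|+\lambda), \]
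where $\gamma$ runs over curves from $x$ to $z$. Since $|\nabla v|\leq\chi|\nabla f|+\lambda$, \eqref{unrestricted} gives $v(y)<3C_1\lambda d$. A curve from $x$ to $y$ whose integral is below this bound has length less than $3C_1d$, so $\chi=1$ along it. Therefore $|f(x)-f(y)|\leq3C_1\lambda d$, and the lemma holds with $N=5C_1+1$.
\end{proof}

By \cite[Sections 3, 5 and 9]{HK00} and chaining, Lemmas \ref{doubling} and \ref{pointwise} imply the Poincar\'e inequality
\begin{equation}\label{PI}
\int_{B}|f-f_B|^2\leq C(n,R)\,r^2\int_B|\nabla f|^2,\qquad B=B(x,r),\quad r\leq R,
\end{equation}
where $f_B$ is the mean of $f$ on $B$.

\subsection{Convergence of the energy}
We use the framework of \cite{KS03} and \cite{GMS15}. Embed the $M_i$ and $X$ isometrically in a proper space $Z$ in which the convergence takes place. We say that $f_i\to f$ in $L^2$ if for every $\eps>0$ there is $\phi\in\Lip_c(Z)$ with
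\[ \|f-\phi\|_{L^2(\mu)}+\limsup_i\|f_i-\phi\|_{L^2(\mu_i)}<\eps . \]
Convergence in $L^2_\loc$ means that $\chi f_i\to\chi f$ in $L^2$ for all $\chi\in\Lip_c(Z)$.

On $X$ we write $|\nabla f|$ for the minimal weak upper gradient and $\E(f)=\int|\nabla f|^2d\mu$ for the Cheeger energy, which is lower semicontinuous on $L^2$. Similarly $\E_i(f)=\int|\nabla f|^2d\mu_i$. The following facts are standard consequences of Lemma \ref{doubling} and \eqref{PI}, see \cite{Che99}, \cite{HK00} and \cite{Kei03}. The last one holds in general by \cite{AGS13}.
\begin{enumerate}[label=(F\arabic*)]
\item $X$ is geodesic and locally doubling, it supports a local Poincar\'e inequality, and its spheres are $\mu$-null. The space $\Lip_c(X)$ is dense in $W^{1,2}(X)$. For Lipschitz $f$, $|\nabla f|$ equals the pointwise Lipschitz constant $\Lip f$ almost everywhere. A Sobolev function agrees with Lipschitz functions on countably many sets which cover almost all of $X$.
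\item A sequence $f_i$ which is bounded in $W^{1,2}$ on every ball has a subsequence converging in $L^2_\loc$ to a function in $W^{1,2}_\loc(X)$.
\item For $f\in W^{1,2}(X)$ there are $\phi_j\in\Lip_c(Z)$ with $\phi_j\to f$ and $\Lip_a\phi_j\to|\nabla f|$ in $L^2(\mu)$. Here $\Lip_a\phi(z)=\lim_{r\to0}\Lip(\phi|_{B(z,r)})$ is upper semicontinuous on $Z$, and it bounds the gradient of $\phi|_{M_i}$.
\end{enumerate}

We shall also blow up. Let $x_i\to x\in X$ and $r_j\to0$. Along a subsequence, $(X,d/r_j,x)$ with its normalized measure converges to a tangent cone $Y$. If $i(j)$ grows quickly enough, then
\begin{equation}\label{blowup}
M_j'=\big(M_{i(j)},\,r_j^{-2}\omega_{i(j)},\,x_{i(j)}\big)\longrightarrow Y .
\end{equation}
Since $M_j'\in\K$, everything proved for $X$ applies to $Y$. Given finitely many sequences converging in $L^2_\loc$, we can also require that after rescaling they are within $1/j$ of their limits on the ball of radius $j$.

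\begin{lemma}\label{noshortcut}
Let $f_i\in C^1(M_i)$ and $\theta\geq0$. If $f_i\to f$ and $(|\nabla f_i|-\theta)_+\to0$ in $L^2_\loc$, then $f$ has a $\theta$-Lipschitz representative.

Moreover, for each $L$ there are uniformly Lipschitz functions $\tilde f_i$ with $|\tilde f_i|\leq L$ which agree with the truncations of $f_i$ at $\pm L$ outside sets whose measure in every ball tends to $0$.
\end{lemma}

\begin{proof}
Let $A_i=\{\Mx_{Nr_0}\big((|\nabla f_i|-\theta)_+^2\big)\leq1\}$. By the weak type estimate for the maximal operator, $\mu_i(B(p_i,R)\setminus A_i)\to0$ for every $R$. By Lemma \ref{pointwise}, the truncations are uniformly Lipschitz on $A_i$. Their Lipschitz extensions give $\tilde f_i$.

After multiplying by a constant, it suffices to show that $f$ is $1$-Lipschitz when $\theta<1$. Fix $\theta<\theta_1<1$. The gradients of $\tilde f_i$ are uniformly bounded, and they are at most $\theta_1$ outside sets whose measure in every ball tends to $0$. Let $w_i=e^{-\beta d(p_i,\cdot)}$, with $\beta=\beta(n)$ so large that the measures $w_i\mu_i$ have bounded mass and uniformly small tails. For each $k$,
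\[ \limsup_i\int\Phi_k(|\nabla\tilde f_i|)\,w_i\,d\mu_i\leq C(n)\sup_l\Phi_l(\theta_1)=:C_0 . \]
Apply Theorem \ref{approx} to $\tilde f_i$, and let $h_\Lambda$ be a limit of the resulting $1$-Lipschitz functions. Let $i\to\infty$ and then $k\to\infty$ in \eqref{approxineq}. The truncation $\tilde f$ of $f$ at $\pm L$ satisfies
\[ \frac\Lambda2\int(\tilde f-h_\Lambda)^2e^{-\beta d(p,\cdot)}\,d\mu\leq C_0 . \]
Since $C_0$ does not depend on $\Lambda$, the function $\tilde f$ is $1$-Lipschitz. Finally let $L\to\infty$.
\end{proof}

Call a sequence $f_i\in C^2(M_i)$ \emph{controlled} if it converges in $L^2_\loc$, and $\nabla f_i$ and $\Delta f_i$ are bounded in $L^4$ on every ball.

\begin{lemma}\label{strong}
If $f_i$ is controlled with limit $f$, then $|\nabla f_i|^2\to|\nabla f|^2$ in $L^2_\loc$.
\end{lemma}

\begin{proof}
By Theorem \ref{hess}, $|\nabla f_i|^2$ is bounded in $W^{1,2}$ on every ball. By (F2) we may assume that $|\nabla f_i|^2\to G^2$ in $L^2_\loc$, with $G\geq0$. We show that $G=|\nabla f|$.

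For $\eta,\phi\in\Lip_c(Z)$,
\[ \int\eta^2|\nabla f_i|^2d\mu_i=\int\eta^2\la\nabla f_i,\nabla\phi\ra\,d\mu_i-\int(f_i-\phi)\big(\eta^2\Delta f_i+2\eta\la\nabla\eta,\nabla f_i\ra\big)d\mu_i . \]
Let $i\to\infty$. Then let $\phi$ approximate $\chi f$ as in (F3), where $\chi$ is a cutoff equal to $1$ near the support of $\eta$. This gives $\|\eta G\|_2\leq\|\eta|\nabla f|\|_2$ for every $\eta$, so $G\leq|\nabla f|$.

Almost every $x$ is a Lebesgue point of $G^2$ and a density point of $\{f=\hat f\}$ for some Lipschitz $\hat f$ with $|\nabla f|(x)=\Lip\hat f(x)$. Choose $y_j\to x$ along which the difference quotients of $\hat f$ tend to $\Lip\hat f(x)$ in absolute value, and blow up with $r_j=d(x,y_j)$. On $M_j'$ consider $(f_{i(j)}-c_j)/r_j$, normalized to have mean zero on the unit ball. The norms of their gradients tend to the constant $G(x)$ in $L^2_\loc$. By \eqref{PI}, (F2) and Lemma \ref{noshortcut}, a subsequence converges to a $G(x)$-Lipschitz function on $Y$. Since $x$ is a density point, this function differs by a constant from a locally uniform limit of $(\hat f-\hat f(x))/r_j$. Hence $\Lip\hat f(x)\leq G(x)$.
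\end{proof}

\begin{lemma}\label{supply}
If $v_i\in C^2(M_i)$, and $v_i$ and $\Delta v_i$ are bounded in $L^2(\mu_i)\cap L^\infty$, then $\nabla v_i$ is bounded in $L^2(\mu_i)\cap L^4(\mu_i)$. In particular, a subsequence is controlled and its limit lies in $W^{1,2}(X)$.
\end{lemma}

\begin{proof}
The $L^2$ bound is clear. Write $v=v_i$ and $u=|\nabla v|$. By Theorem \ref{hess} with $\chi=1$,
\[ \|u\|_4^4=-\int v\Div(u^2\nabla v)\leq\|v\|_\infty\big(\|u\|_4^2\|\Delta v\|_2+2\|u\|_2\|\nabla_{\nabla v}\nabla v\|_2\big)\leq C\big(1+\|u\|_4^2\big). \]
The last assertion follows from (F2) and Lemma \ref{strong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
By (F3) and a diagonal argument, every $f\in W^{1,2}(X)$ is an $L^2$ limit of functions $f_i$ with $\limsup\E_i(f_i)\leq\E(f)$.

Conversely, let $f_i$ be bounded in $W^{1,2}(\mu_i)$ and converge to $f$ in $L^2_\loc$. We claim that
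\begin{equation}\label{liminf}
\E(f)\leq\liminf_i\E_i(f_i).
\end{equation}
By approximation and truncation we may assume that each $f_i$ is Lipschitz and that $|f_i|\leq L$. For $t>0$ put $v_i=(1-t\Delta)^{-1}f_i$. Then $\E_i(v_i)\leq\E_i(f_i)$ and $\|v_i-f_i\|_2^2\leq t\E_i(f_i)$. Lemma \ref{supply} applies by the maximum principle. By Lemma \ref{strong}, a subsequential limit $v$ satisfies $\E(v)\leq\liminf\E_i(f_i)$ and $\|v-f\|_2^2\leq Ct$. Letting $t\to0$ proves \eqref{liminf}.

Thus $\E$ is the $\Gamma$-limit of the quadratic forms $\E_i$, and so it is quadratic. If $X$ is compact, then (F2) gives compactness in $L^2$, and the min-max values converge (\cite{KS03}).
\end{proof}

We record some consequences. Since $\E$ is quadratic, it is a strongly local regular Dirichlet form. The polarization $\la\nabla f,\nabla h\ra$ of $|\nabla f|^2$ is bilinear and obeys the Leibniz and chain rules (\cite[Section 4.3]{AGS14}). Let $\Delta$ be the generator, and put $\mathcal R=(1-\Delta)^{-1}$ and $P_t=e^{t\Delta}$.

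A \emph{test function} is a function $\mathcal R\phi$ with $\phi\in\Lip_c(Z)$. Test functions are dense in $W^{1,2}(X)$. The corresponding functions $(1-\Delta)^{-1}\phi$ on $M_i$ minimize $\E_i(v)+\|v-\phi\|_2^2$. By Lemma \ref{supply} and the two inequalities just proved, they form a controlled sequence with limit $\mathcal R\phi$. For any two controlled sequences, Lemma \ref{strong} gives
\begin{equation}\label{products}
\la\nabla f_i,\nabla h_i\ra\to\la\nabla f,\nabla h\ra\quad\text{in }L^2_\loc .
\end{equation}

If $f\in W^{1,2}(X)$ and $|\nabla f|\leq1$, then approximation by test functions and a diagonal argument produce a sequence as in Lemma \ref{noshortcut}. Hence $f$ is $1$-Lipschitz. Truncating between $\pm(R-d(p,\cdot))_+$ extends this to $W^{1,2}_\loc$. So $d$ is the intrinsic distance of $\E$. By (F1) and Sturm's Gaussian estimates (\cite{Stu95}, \cite{Stu96}), $P_t$ has a continuous positive kernel $p_t$, and
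\begin{equation}\label{gauss}
\liminf_{t\to0}\,4t\log\frac{p_t(y,y)}{p_t(z,y)}\geq d(y,z)^2 .
\end{equation}

\subsection{Tangent cones}
We write $\Gram(F)$ for the matrix of inner products of the gradients of the components of a map $F$.

\begin{proof}[Proof of Theorem \ref{main} (2)]
\emph{Step 1: charts.} Fix a countable set of test functions which is dense in $W^{1,2}(X)$. By \eqref{products}, any $2n+1$ of them have singular Gram matrix almost everywhere. Choose at each point a longest tuple with invertible Gram matrix. This divides almost all of $X$ into countably many Borel sets $U$. Each $U$ comes with test functions $F=(v^1,\dots,v^k)$, $k\leq2n$, such that almost everywhere on $U$,
\begin{equation}\label{rank}
\det\Gram(F)>0,\qquad\det\Gram(F,h)=0\quad\text{for each }h\in W^{1,2}(X).
\end{equation}
By (F1) we may assume that $F$ agrees on $U$ with a Lipschitz map $\hat F$.

Let $F_i=(v_i^1,\dots,v_i^k)$ be the approximating maps on $M_i$. By Theorem \ref{hess} and Lemma \ref{supply}, the measures
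\[ \sum_{\alpha,\gamma}\big(|\nabla_{\nabla v_i^\gamma}\nabla v_i^\alpha|^2+|\nabla_{J\nabla v_i^\gamma}\nabla v_i^\alpha|^2\big)\mu_i \]
have bounded mass. Along a subsequence they converge to a finite measure $\vartheta$. Call $x\in U$ \emph{good} if it is a density point of $U$, an $L^2$-Lebesgue point of $\Gram(F)$ with invertible value, and
\[ \limsup_{r\to0}\vartheta(B(x,r))/\mu(B(x,r))<\infty . \]
Almost every point of $U$ is good.

\smallskip
\emph{Step 2: blowing up.} Let $x$ be good, and let $Y$ be a tangent cone at $x$ along $r_j\to0$. After a linear change of $F$ we have $\Gram(F)(x)=I$. In \eqref{blowup} put
\[ F_j'=(f_j^1,\dots,f_j^k)=(F_{i(j)}-c_j)/r_j, \]
with mean zero on the unit ball. Rescaling preserves Gram matrices and multiplies second derivatives by $r_j$. If $i(j)$ grows quickly enough, the following therefore hold on every ball.
\begin{enumerate}[label=(\alph*)]
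\item $\Gram(F_j')\to I$ in $L^2$, $\Delta f_j^\alpha\to0$ uniformly, and $\nabla_{\nabla f_j^\gamma}\nabla f_j^\alpha$ and $\nabla_{J\nabla f_j^\gamma}\nabla f_j^\alpha$ tend to $0$ in $L^2$.
\item If $h_j\in C^2(M_j')$, and $h_j$ and $\Delta h_j$ are bounded in $L^2\cap L^\infty$ on $M_j'$, then the part of $\nabla h_j$ orthogonal to $\nabla f_j^1,\dots,\nabla f_j^k$ tends to $0$ in measure.
\end{enumerate}
To arrange (b), fix $j$. Let $\mathcal B_i$ be the set of $h\in C^2(M_i)$ for which these four norms are at most $j$ after rescaling by $r_j$. Every sequence $h_i\in\mathcal B_i$ has a controlled subsequence by Lemma \ref{supply}. So \eqref{products} and \eqref{rank} give
\[ \limsup_{i\to\infty}\sup_{h\in\mathcal B_i}\int_{B(x_i,Rr_j)}\min\{1,\det\Gram(F_i,h)\}\,d\mu_i\leq\mu\big(B(x,Rr_j)\setminus U\big). \]
Choose $i(j)$ so that this holds for $R=1,\dots,j$ up to an error $\mu(B(x,r_j))/j$. Then (b) follows from (a), because $x$ is a density point of $U$.

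Along a subsequence $F_j'$ is controlled. Its limit $F_\infty=(f^1,\dots,f^k):Y\to\R^k$ has $\Gram(F_\infty)=I$. By Lemma \ref{noshortcut}, applied to unit linear combinations of the components, $F_\infty$ is $1$-Lipschitz. Put $D_\alpha h=\la\nabla f^\alpha,\nabla h\ra$. By (b) and \eqref{products},
\begin{equation}\label{span}
|\nabla h|^2=\sum_\alpha(D_\alpha h)^2
\end{equation}
for test functions on $Y$, and hence for all $h\in W^{1,2}_\loc(Y)$.

\smallskip
\emph{Step 3: $D_\alpha$ commutes with the heat flow.} We drop the index $\alpha$. Let $v,w$ be test functions on $Y$, with approximations $v_j,w_j$ on $M_j'$. We claim that
\begin{equation}\label{killing}
\nabla^2f_j(\nabla v_j,\nabla w_j)\to0\quad\text{in $L^1$ on every ball.}
\end{equation}
By Theorem \ref{hess}, $\xi_j=\nabla_{\nabla v_j}\nabla f_j$ is bounded in $L^2$ on balls. So $\la\xi_j,\nabla w_j\ra$ is bounded in $L^{4/3}$ there, and it suffices to prove convergence in measure. Outside sets of vanishing measure, (a) and (b) let us write $\nabla w_j=\sum_\gamma c_j^\gamma\nabla f_j^\gamma+n_j$, with $|c_j^\gamma|\leq2|\nabla w_j|$ and $n_j\to0$ in measure. Then $\la\xi_j,n_j\ra\to0$ in measure. By (a), so does
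\[ c_j^\gamma\la\xi_j,\nabla f_j^\gamma\ra=c_j^\gamma\la\nabla_{\nabla f_j^\gamma}\nabla f_j,\nabla v_j\ra . \]
This proves \eqref{killing}.

On any Riemannian manifold,
\begin{multline*}
\Div\big(\la\nabla f,\nabla v\ra\nabla w+\la\nabla f,\nabla w\ra\nabla v-\la\nabla v,\nabla w\ra\nabla f\big)\\
=2\nabla^2f(\nabla v,\nabla w)+\la\nabla f,\nabla v\ra\Delta w+\la\nabla f,\nabla w\ra\Delta v-\la\nabla v,\nabla w\ra\Delta f .
\end{multline*}
Integrate this on $M_j'$ against a cutoff which equals $1$ on the ball of radius $R$ and has gradient at most $1/R$. As $j\to\infty$, the left side contributes at most $C/R$. Indeed $|\nabla f_j|\to1$ in $L^2_\loc$, while $\nabla v_j$ and $\nabla w_j$ are bounded in $L^2\cap L^4$. On the right side we use \eqref{killing}, \eqref{products}, (a), and the $L^2_\loc$ convergence of $\Delta v_j$ and $\Delta w_j$. Treat $\Div(v_jw_j\nabla f_j)$ in the same way, and let $R\to\infty$. We obtain
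\begin{equation}\label{skew}
\int_Y(Dv\,\Delta w+Dw\,\Delta v)=0,\qquad\int_Y(w\,Dv+v\,Dw)=0 .
\end{equation}
The second identity extends to all $v,w\in W^{1,2}(Y)$. With $v=\mathcal R\phi$ and $w=\mathcal R\psi$, the two identities give
\[ \int_Y\psi\,D\mathcal R\phi=-\int_Y\phi\,D\mathcal R\psi=\int_Y\psi\,\mathcal RD\phi . \]
Hence $D\mathcal R=\mathcal RD$ on $W^{1,2}(Y)$. By the spectral theorem, $P_t$ is a norm limit of polynomials in $\mathcal R$, both on $L^2$ and on $W^{1,2}$. So $DP_t=P_tD$ on $W^{1,2}(Y)$.

\smallskip
\emph{Step 4: $F_\infty$ is an isometry.} Let $\phi,\psi\in\Lip_c(Y)$, and let $f_L$ be $f$ truncated at $\pm L$. For $0<s<t$,
\[ \frac d{ds}\int_Yf_L\,P_s\phi\,P_{t-s}\psi=\int_{\{|f|<L\}}\big(P_s\phi\,DP_{t-s}\psi-P_{t-s}\psi\,DP_s\phi\big). \]
By Step 3, the right side tends boundedly to $-2\int\psi\,DP_t\phi$ as $L\to\infty$. Integration in $s$ gives
\begin{equation}\label{commutator}
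2t\,D_\alpha P_t\phi=P_t(f^\alpha\phi)-f^\alpha P_t\phi .
\end{equation}
Take $\phi\geq0$ of integral $1$, supported in $B(y,\eps)$. Then \eqref{commutator} gives
\[ \big|2t\,D_\alpha\log P_t\phi+f^\alpha-f^\alpha(y)\big|\leq\eps . \]
By \eqref{span}, the function $\log P_t\phi+|F_\infty-F_\infty(y)|^2/(4t)$ has gradient at most $\sqrt k\,\eps/(2t)$, so it is Lipschitz with this constant. Letting $\eps\to0$ yields
\[ p_t(z,y)=p_t(y,y)\exp\Big(-\frac{|F_\infty(z)-F_\infty(y)|^2}{4t}\Big). \]
By \eqref{gauss}, $|F_\infty(z)-F_\infty(y)|\geq d(y,z)$. Thus $F_\infty$ is an isometric embedding with closed image. For $\zeta\in C_c^\infty(\R^k)$, the second identity in \eqref{skew} gives $\int_Y(\partial_\alpha\zeta)\circ F_\infty=0$. The image of the measure of $Y$ is therefore a positive multiple of Lebesgue measure, and $F_\infty$ is onto.

\smallskip
\emph{Step 5: rectifiability.} Put $L_x=\Gram(F)(x)^{-1/2}$. Since $x$ is a density point of $U$, every blow-up of $L_x\hat F$ at $x$ is one of the maps $F_\infty$, up to a translation. Hence at each good point,
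\[ \lim_{y\to x}\frac{|L_x(\hat F(y)-\hat F(x))|}{d(x,y)}=1 . \]
Group the good points according to a rational matrix close to $L_x$ and a radius below which this ratio is close to $1$. Cut each group into pieces of diameter less than that radius. This gives the $(1+\eps)$-bi-Lipschitz pieces.

Finally, by \eqref{rank} and (F1), for each Lipschitz $h$ and almost every $x\in U$ there is a unique $a\in\R^k$ with $\Lip(h-a\cdot\hat F)(x)=0$. So $(U,\hat F)$ is a differentiability chart in the sense of Cheeger. By \cite{DMR17}, $\hat F_*(\mu|_U)$ is absolutely continuous with respect to Lebesgue measure for every such chart. Thus $\mu|_U\ll\Hm^k$.
\end{proof}

\subsection{Convergence of the volume}

\begin{proof}[Proof of Theorem \ref{main} (3)]
By Theorem \ref{GZ} we may pass to a subsequence with $\vol B(p_i,1)\to V\in[0,\infty)$. The volume measures converge to $V\mu$, and spheres are $\mu$-null. It suffices to prove that $V\mu=\Hm^{2n}$.

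Put $c_n=\pi^n/n!$. As $r\to0$, Lemma \ref{doubling} and Theorem \ref{GZ} give, locally uniformly in $x$,
\begin{equation}\label{densities}
\mu(B(x,r))\geq cr^{2n},\qquad V\mu(B(x,r))\leq(1+o(1))\,c_nr^{2n}.
\end{equation}
Hence $\Hm^{2n}$ is locally finite and $V\mu\ll\Hm^{2n}\ll\mu$. The pieces in (2) with $k<2n$ are $\Hm^{2n}$-null, so both measures are carried by the pieces with $k=2n$. On a rectifiable space of locally finite measure, Hausdorff measure has density $1$ almost everywhere (\cite{Kir94}). By differentiation of measures and \eqref{densities}, it remains to show that
\begin{equation}\label{lowerdensity}
\liminf_{r\to0}r^{-2n}\,V\mu(B(x,r))\geq c_n
\end{equation}
at each good point with $k=2n$.

Blow up as in Step 2, along a sequence realizing the lower limit. We can also require that the Riemannian volume $V_j'$ of the unit ball of $M_j'$ differs from $r_j^{-2n}V\mu(B(x,r_j))$ by $o(1)$. The Jacobian $\det dF_j'$ is the Pfaffian of the matrix $\la J\nabla f_j^\alpha,\nabla f_j^\gamma\ra$. By (a), the gradients of its entries tend to $0$ in $L^2_\loc$. By \eqref{PI}, along a subsequence the Jacobian converges in measure to a constant. This constant is $\pm1$, since $\Gram(F_j')\to I$.

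Let $\tilde F_j$ be the uniformly Lipschitz modification of $F_j'$ given by Lemma \ref{noshortcut}, with $L=4$. On the ball of radius $3$ it converges uniformly to the isometry $F_\infty$, which sends the base point to $0$. For large $j$, the restriction of $\tilde F_j$ to the ball $B_j$ of radius $2$ therefore has a constant degree $d_j\in\mathbb Z$ over the unit ball of $\R^{2n}$. If $\zeta$ is continuous, supported in that unit ball and of integral $1$, then
\[ d_j=\int_{B_j}\zeta(\tilde F_j)\det d\tilde F_j\,d\vol=V_j'\big(\pm c_n^{-1}+o(1)\big). \]
So $d_j\neq0$ for large $j$, and $\liminf V_j'\geq c_n$. This proves \eqref{lowerdensity}, and with it Theorem \ref{main}.
\end{proof}

\section{Bochner--Kodaira type estimates}\label{bochner}

We first carry out the computation of \cite[Theorem 1.5]{WY25} for complex-valued functions, which makes polarization possible.

\begin{proof}[Proof of Theorem \ref{hess}]
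We may assume that $f$ and $h$ are smooth. Let $F$ be a smooth complex-valued function. Subscripts denote covariant derivatives in a unitary frame, and repeated indices are summed. Put
\[ V^i=\overline{F_i},\quad U=F_iV^i,\quad T_k=F_{ik}V^i,\quad\alpha_{\bar k}=F_{i\bar k}V^i,\quad\alpha'_i=F_{i\bar k}F_k, \]
and let $s=(F_{i\bar j})$ and $\square F=F_{i\bar i}$. Then $U_k=T_k+\overline{\alpha_{\bar k}}$. The Ricci identity gives
\[ (F_{ij\bar k}-F_{i\bar kj})V^iV^jF_k=R(V,\overline V,V,\overline V)\geq-U^2,\qquad F_{i\bar kk}=(\square F)_i . \]
By the product rule,
\begin{align*}
\nabla_{\bar k}(T_jV^jF_k)-\nabla_j(\alpha_{\bar k}F_kV^j)&=R(V,\overline V,V,\overline V)+2|T|^2-|\alpha'|^2-\alpha_{\bar k}T_k\\
&\qquad+T_jV^j\,\square F-\alpha_{\bar k}F_k\,\overline{\square F},\\
\nabla_k\big(U\alpha_{\bar k}-UV^k\square F\big)&=U|s|^2+|\alpha|^2+\alpha_{\bar k}T_k-U|\square F|^2-U_kV^k\,\square F .
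\end{align*}
Add twice the second identity to the first and take real parts. Put $N^2=|T|^2+U|s|^2$. Since $|\alpha|^2$ and $|\alpha'|^2$ are at most $U|s|^2$, we get a real vector field $W$ with
\[ |W|\leq CUN,\qquad\Div W\geq N^2-U^2-CN\sqrt U\,|\square F|-CU|\square F|^2 . \]
Integration against $\chi^2$ gives
\begin{equation}\label{complexbochner}
\int\chi^2\big(|T|^2+U|s|^2\big)\leq C\int\Big(\chi^2|\square F|^4+\big(\chi^2+|\nabla\chi|^2\big)U^2\Big).
\end{equation}

The tensors $F_{ik}\overline{F_i}$ and $F_{i\bar j}\overline{F_k}$ are sesquilinear in $F$. Apply \eqref{complexbochner} to $F=f+\epsilon h$ for the four values with $\epsilon^4=1$. Polarization bounds $\chi f_{ik}h_{\bar i}$ and $\chi f_{i\bar j}h_{\bar k}$ in $L^2$. The components of $\nabla_{\nabla h}\nabla f$ and $\nabla_{J\nabla h}\nabla f$ are linear combinations of $f_{ik}h_{\bar i}$, $f_{k\bar i}h_i$ and their conjugates, so the theorem follows.
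\end{proof}

For Theorem \ref{approx} we use two real identities of \cite{FWY26}. In that paper they are applied to the solution of a quasilinear equation of quartic growth. We apply them to a sequence of equations whose growth exponents tend to infinity.

Let $f$ be smooth. On $\{\nabla f\neq0\}$ put $u=|\nabla f|$ and $\nu=\nabla f/u$, and write
\[ \nabla u=\nabla_\nu\nabla f=a\nu+cJ\nu+P,\qquad\nabla_{J\nu}\nabla f=c\nu+bJ\nu+JQ, \]
with $P,Q$ orthogonal to $\nu$ and $J\nu$. Let $\tau=\Delta f-a-b$. Let $S=\nabla^2f-J\nabla^2fJ$, let $S_\perp$ be its block on the orthogonal complement of $\nu$ and $J\nu$, and put $\sigma=|S_\perp|^2/2$. Since $S_\perp$ has trace $2\tau$, we have $\sigma\geq\tau^2/n$.

\begin{lemma}[{\cite[Lemma 2.1]{FWY26}}]\label{identities}
On $\{u>0\}$,
\begin{align*}
\Div\big(u(P+Q-\tau\nu)\big)&=\sigma-\tau^2-2\tau(a+b)+2|P+Q|^2,\\
\Div\big(u^3(b\nu-cJ\nu)\big)&=u^2\big(4(ab-c^2)+b\tau+3\la P,Q\ra-|Q|^2-u^2\HSC(\nu)\big).
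\end{align*}
\end{lemma}

\begin{proof}
Put $\xi=\nabla f$. Since $dd^cf$ is closed, $\Div S=d\Delta f$. Hence $\Div(S\xi-\xi\Delta f)=|S|^2/2-(\Delta f)^2$. This is the first identity, because $S\nu=(a+b)\nu+P+Q$.

The second vector field is $\la\nabla_{J\xi}\xi,J\xi\ra\xi-\la\nabla_\xi\xi,J\xi\ra J\xi$. We have $\Div J\xi=0$ and $[\xi,J\xi]=J\nabla_\xi\xi-\nabla_{J\xi}\xi$. So its divergence is
\[ -u^4\HSC(\nu)+u^2b\,\Delta f+3\la J\nabla_\xi\xi,\nabla_{J\xi}\xi\ra-|\nabla_{J\xi}\xi|^2, \]
which expands to the stated expression.
\end{proof}

The next estimate is uniform in the growth exponent $e$, provided that $e$ varies slowly.

\begin{lemma}\label{weighted}
Let $M\in\K$ and $dm=w\,d\vol$, with $w$ smooth and $|\nabla\log w|\leq\beta$. Let $A$ be smooth, positive on $(0,\infty)$ and equal to $u$ near $0$. Suppose that $e=uA'/A$ and $\eta=ue'/e$ satisfy $e\geq1$ and $0\leq\eta\leq\sqrt{e/n}$. For smooth $f$ put $\rho=w^{-1}\Div(wA(u)\nu)$. Then
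\[ \int_{\{u>0\}}\frac Au\,e^2a^2\,dm\leq C(n,\beta)\int_{\{u>0\}}e\Big(\frac uA\,\rho^2+uA\Big)dm . \]
\end{lemma}

\begin{proof}
We have $\Div(A\nu)=(A/u)\ell$, where $\ell=ea+b+\tau$. Thus
\begin{equation}\label{ell}
|\ell|\leq\frac uA|\rho|+\beta u .
\end{equation}
Consider the vector field
\[ W=A\,(P+Q-\tau\nu)-eA\,(b\nu-cJ\nu). \]
Near $\{u=0\}$ it is linear in $\nabla^2f$ and positively homogeneous of degree one in $\nabla f$. So it extends by zero to a Lipschitz field, whose divergence vanishes almost everywhere on $\{u=0\}$. By Lemma \ref{identities} and the product rule,
\begin{align*}
\frac uA\Div W={}&\sigma-\tau^2-2\tau(a+b)+2|P+Q|^2+(e-1)\big(|P|^2+\la P,Q\ra-a\tau\big)\\
&-e\big((e+1+\eta)(ab-c^2)+b\tau+3\la P,Q\ra-|Q|^2-u^2\HSC(\nu)\big).
\end{align*}
After the substitution $ea=\ell-b-\tau$, the right side becomes
\begin{align*}
&eu^2\HSC(\nu)+e(e+1+\eta)c^2+(e-1)|P-Q|^2+2|P|^2+\la P,Q\ra+3|Q|^2\\
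&+\sigma+\frac{\tau^2}e+(e+1+\eta)b^2+\Big(\eta+\frac1e\Big)b\tau-\ell\Big(\Big(1+\frac1e\Big)\tau+(e+1+\eta)b\Big).
\end{align*}
Now $\eta|b\tau|\leq eb^2/2+\tau^2/(2n)$ and $|b\tau|/e\leq\tau^2/e+b^2/4$. With
\[ N^2=\tau^2+eb^2+ec^2+|P|^2+|Q|^2 \]
we obtain
\[ \frac uA\Div W\geq\frac{N^2}{4n}-C(n)\,e\,(\ell^2+u^2),\qquad|W|\leq CA\sqrt e\,N . \]
Since $\int\Div W\,dm=-\int\la W,\nabla\log w\ra\,dm$, Young's inequality gives
\[ \int\frac AuN^2\,dm\leq C\int\frac Au\,e\,(\ell^2+u^2)\,dm . \]
The lemma follows from $e^2a^2\leq3(\ell^2+b^2+\tau^2)$ and \eqref{ell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
\emph{Step 1: the functions $\Phi_k$.} Fix a smooth nondecreasing function $\kappa$ on $[0,\infty)$ with $\kappa'\leq1$, $\kappa(t)=t$ near $0$ and $\kappa=1$ on $[2,\infty)$. Put
\[ e_\infty(u)=\kappa\Big(\frac{|\log u|}{12\sqrt n}\Big)^{-4},\qquad0\leq u<1 . \]
This function equals $1$ for $u\leq u_0:=\exp(-24\sqrt n)$, tends to infinity as $u\to1$, and satisfies $0\leq ue_\infty'\leq e_\infty^{5/4}/(3\sqrt n)$.

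Fix a smooth concave nondecreasing function $\gamma$ with $\gamma(t)=t$ for $t\leq0$ and $\gamma=1$ on $[2,\infty)$. Let $e_0=1$. For $k\geq1$ let $e_k=k+\gamma(e_\infty-k)$ on $[0,1)$ and $e_k=k+1$ on $[1,\infty)$. Define
\[ A_k(u)=u\exp\int_0^u\frac{e_k(t)-1}t\,dt,\qquad\Phi_k(u)=\int_0^uA_k(t)\,dt . \]
Then $uA_k'/A_k=e_k$ and $\Phi_0(u)=u^2/2$. Since $e_k\leq e_\infty$ on $[0,1)$, we have $\sup_k\Phi_k(\theta)<\infty$ for $\theta<1$. Moreover,
\begin{equation}\label{properties}
0\leq\frac{ue_k'}{e_k}\leq\frac{e_k^{1/4}}{\sqrt n},\qquad\frac{uA_k}{e_k+1}\leq\Phi_k\leq uA_k,\qquad e_k^{5/2}\leq5^{5/2}\,\frac{A_k}u .
\end{equation}
The first holds because $e_\infty\leq e_k+1\leq2e_k$ wherever $e_k'\neq0$. The second holds because $e_k$ is nondecreasing. For the third, note that $A_k\geq u$, and that $ue_k^{5/2}/A_k$ is nonincreasing where $e_k\geq5$, by the first.

Next, $e_{k+1}\leq e_k+1$. Also $e_{k+1}=e_k$ on $[0,u]$ unless both $u>u_0$ and $e_k(u)\geq(k+1)/2$. In the latter case $\Phi_{k+1}(u)\leq(u/u_0)\Phi_k(u)$. In both cases,
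\begin{equation}\label{increment}
\Phi_{k+1}(u)\leq\Phi_k(u)+\frac{C(n)}{(k+1)^{3/2}}\,u^3A_k(u)\,e_k(u)^{3/2}.
\end{equation}

\smallskip
\emph{Step 2: higher integrability of minimizers.} By approximation and the Arzel\`a--Ascoli theorem, we may assume that $f$ and $w$ are smooth, with $\beta+1$ in place of $\beta$. From now on $C$ depends only on $n,\beta,L,\Lambda$. Let $v_k$ minimize
\[ \int_M\Big(\Phi_k(|\nabla v|)+\frac\Lambda2(v-f)^2\Big)dm \]
on $W^{1,k+2}(M)$, and let $I_k$ be the minimum. Truncation shows that $|v_k|\leq L$. The function $\Phi_k(|\xi|)$ is smooth, and its Hessian is comparable to $(1+|\xi|)^k$ times the identity. Hence $v_k$ is smooth (\cite[Chapters 4 and 5]{LU68}).

Use the notation $u,\nu,a$ for $v_k$, and drop the index $k$ from $A,e,\Phi$. The Euler--Lagrange equation is
\[ w^{-1}\Div(wA\nu)=\rho:=\Lambda(v_k-f),\qquad\text{where}\quad|\rho|\leq2\Lambda L,\quad\int\rho^2dm\leq2\Lambda I_k . \]
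By Lemma \ref{weighted} and \eqref{properties},
\begin{equation}\label{abound}
\int\frac Au\,e^2a^2\,dm\leq CI_k+C\int euA\,dm .
\end{equation}
As in the classical integral gradient estimates of \cite{LU68}, we test the equation with $v_k\zeta(u)$. We take $\zeta=u^2e^{3/2}$ and obtain
\[ \int uA\zeta\,dm\leq C\int\zeta\,dm+L\int A\zeta'|a|\,dm . \]
By \eqref{properties}, $\zeta\leq C\Phi$ and $0\leq\zeta'\leq4ue^{7/4}$. Hence
\[ A\zeta'|a|\leq4\,(uA\zeta)^{1/2}\Big(\frac Au\,e^2a^2\Big)^{1/2}. \]
Together with \eqref{abound}, this gives $\int uA\zeta\,dm\leq CI_k+C\int euA\,dm$.

For every $\delta\in(0,1)$ we have $euA\leq\delta uA\zeta+C(n,\delta)\Phi$. Indeed, if $e\geq\delta^{-2}u_0^{-4}$, then $u>u_0$ and so $e\leq\delta\zeta$. Otherwise we use $euA\leq e(e+1)\Phi$. Taking $\delta$ small, we conclude that
\begin{equation}\label{higher}
\int u^3A_k(u)\,e_k(u)^{3/2}\,dm\leq CI_k,
\end{equation}
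with $C$ independent of $k$.

\smallskip
\emph{Step 3: iteration.} Use $v_k$ as a competitor for $I_{k+1}$. By \eqref{increment} and \eqref{higher},
\[ I_{k+1}\leq\big(1+C(k+1)^{-3/2}\big)I_k . \]
Since $f$ is a competitor for $I_k$, we get for all $l\geq k$,
\begin{equation}\label{final}
I_l\leq\exp\Big(\frac C{\sqrt{k+1}}\Big)\int_M\Phi_k(|\nabla f|)\,dm .
\end{equation}
As $\Phi_l(u)\geq u^2/2$, a subsequence of $v_l$ converges to some $h$ in $L^2$ and weakly in $W^{1,2}$. For $u\geq1$ we have $\Phi_l(u)\geq(u^{l+2}-1)/(l+2)$. Since $I_l$ is bounded, $(|\nabla v_l|-\theta)_+\to0$ in $L^2$ for every $\theta>1$. Hence $h$ is $1$-Lipschitz, and $|h|\leq L$. Finally,
\[ \frac\Lambda2\int_M(f-h)^2\,dm\leq\limsup_{l\to\infty}I_l, \]
and \eqref{final} gives \eqref{approxineq} for every $k$.
\end{proof}

\end{document}
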